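\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\PN}{\mathcal P}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title{A nonlocal immersed boundary model with second order convergence
for moving elastic membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The immersed boundary method couples an elastic membrane to an
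incompressible fluid through a smoothed delta function. It has long been
asked whether the method converges for the coupled problem, and whether it
can be made second order accurate for a thin membrane. We carry the
boundary equation of the nonlocal Dirichlet model of Wang and Shi over to
the membrane. This adds to the membrane velocity a local, symmetric,
nonnegative multiple of the force, with no free parameter. For piecewise
smooth Navier--Stokes flows in two and three dimensions, we prove that
spectral discretizations of the new model converge with second order in the
kernel width, and that without the new term they are at best first order.
The same stability argument shows that Peskin's unmodified finite difference
scheme in two dimensions, with continuous time, converges for the fully
coupled nonlinear problem with order at least one half.
\end{abstract}

\section{Introduction}

The immersed boundary (IB) method was introduced by Peskin to simulate heart
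valves \cite{Peskin72,Peskin02} and is now a standard tool for
fluid--structure interaction \cite{GP20}. The fluid is computed on a fixed
grid. A smoothed delta function of width $\delta$ spreads the elastic force
to the fluid, and the same function interpolates the fluid velocity back to
the structure. The two operations are adjoint, so the method has an exact
energy law.

For a thin membrane, however, the velocity has a kink exactly where it is
interpolated. Formally second order IB schemes then show first order
convergence \cite{LP00}, and second order is observed when the structure has
a thickness \cite{GP05}. The immersed interface method \cite{LL97} recovers
the accuracy by building jump conditions into the stencils, but spreading
and interpolation are then no longer adjoint.

Convergence itself is a second open question; see \cite{Peskin02,Mori08}.
Mori \cite{Mori08} and Liu and Mori \cite{LM12,LM14} proved convergence of
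the Stokes velocity when the curve and the force are \emph{given}, and
Heltai and Lei \cite{HL20} treated elliptic problems with a given
regularized source. The moving problem is well posed in Stokes flow
\cite{LT19,MRS19}. The closest work to ours is by Tong \cite{Tong21}, who
proved error estimates for the regularized motion of a Hookean string in
two-dimensional Stokes flow, without a fluid grid. We know of no convergence
proof for the IB method on a grid when the membrane moves under its own
elastic force, nor for the regularized model with inertia.

In this paper we address both questions. Let $d\in\{2,3\}$,
$\T^d=\R^d/\mathbb Z^d$, and let $\Sigma$ be a closed connected smooth
Riemannian manifold of dimension $d-1$. A membrane $X(\theta,t)$,
$\theta\in\Sigma$, with energy $\int_\Sigma W(\nabla X)\dd\theta$ moves in a
fluid of viscosity $\mu>0$ according to
\begin{equation}\label{eq:exact}
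\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p-\mu\Delta u
 =\int_\Sigma F\,\boldsymbol\delta_0(x-X)\dd\theta,\qquad \dv u=0,\\
&\partial_tX=u(X),\qquad F=\dv_\Sigma W'(\nabla X),
\end{aligned}\right.
\end{equation}
where $\boldsymbol\delta_0$ is the Dirac mass. The IB method replaces
$\boldsymbol\delta_0$ by a kernel $\phi_\delta$. It smooths twice, so its
membrane moves approximately with $R_\delta*u$, where $R=\phi*\phi$.

Wang and Shi \cite{WS23} met a similar average when imposing a Dirichlet
condition in the point integral method \cite{LSS17}. They take the normal
derivative as an auxiliary unknown and close the system by writing the point
integral formula at boundary points. There they use the kernel that spreads
the flux, which gives symmetry, and they pull the unknown out of the surface
integral, which gives a nonnegative local term. Applied on both sides of the
membrane $\Gamma$, their boundary equation becomes
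\begin{equation}\label{eq:pim}
u(x)\approx R_\delta*u(x)
-\delta^2\jump{\partial_nu}(x)\int_\Gamma\bar R_\delta(x-y)\dd S_y,
\qquad x\in\Gamma,
\end{equation}
where $\nabla\bar R(y)=-yR(y)$ and $\jump{\cdot}$ is the jump across
$\Gamma$. The auxiliary unknown is now tied to the force by
$\mu\jump{\partial_nu}=-P_\tau F/\J$, where $P_\tau$ is the tangential
projection and $\dd S=\J\dd\theta$. On a hyperplane through the origin,
integration by parts gives $P_\tau\int\bar R=\int R\,y\otimes y$. Thus
neither the normal nor the area element has to be computed, and we arrive at
the model
\begin{equation}\label{eq:model}
\left\{\begin{aligned}
&\partial_tv+v\cdot\nabla v+\nabla\pi-\mu\Delta v
 =\int_\Sigma G\,\phi_\delta(x-Y)\dd\theta,\qquad \dv v=0,\\
&\partial_tY=J_Yv+M[Y]\,G,\qquad G=\dv_\Sigma W'(\nabla Y),
\end{aligned}\right.
\end{equation}
in which
\[
J_Yv=(\phi_\delta*v)(Y),\qquad
M[Y](\theta)=\int_\Sigma K\big(Y(\theta)-Y(\theta')\big)\dd\theta',\qquad
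K(y)=\frac1\mu R_\delta(y)\,y\otimes y.
\]
The classical IB model is obtained by deleting $M$.

\begin{remark}
Corrections proportional to the local force are known for a one-dimensional
IB model \cite{BL92} and for regularized layer potentials \cite{BLai01,NC14}.
Tong \cite{Tong21} identified the tangential leading error of the
regularized Stokes problem and showed that special mollifiers improve the
accuracy. We do not claim the form of this error as new.
\end{remark}

Our first result is that spectral discretizations of \eqref{eq:model}
converge to \eqref{eq:exact} with rate $O(\delta^2)$ in two and three
dimensions. Our second result is that Peskin's finite difference scheme,
without any modification, converges in two dimensions. The main difficulty
in both is stability. Displacing the membrane by $e$ displaces the kink, and
this changes $\nabla u$ by about $|e|^{1/2}$ in $L^2$, too much for
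Gronwall's inequality. We therefore compare the computed velocity with a
field whose kink has been moved to the computed membrane. Fischer and Hensel
\cite{FH20} compensate a kink in a related way in their weak--strong
uniqueness theorem for two-phase flow, and Piola transforms are a usual tool
in such theorems for fluid--structure problems \cite{SS22}. Here only the
part of the velocity that vanishes on the membrane is transported, so that
the cost is linear in $\|e\|_{H^1}$.

Section~\ref{sec:prelim} collects assumptions and basic estimates, and
Section~\ref{sec:main} states the results for \eqref{eq:model}. They are
proved in Sections~\ref{sec:well} and~\ref{sec:conv}.
Section~\ref{sec:classical} shows that $M$ cannot be dropped,
Section~\ref{sec:peskin} treats Peskin's scheme, and
Section~\ref{sec:end} concludes.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(u,p,X)$ is a fixed solution of \eqref{eq:exact} on $[0,T]$.

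\begin{assumption}[Assumptions on the solution]\label{as:sol}
$X\in C^\infty(\Sigma\times[0,T];\R^d)$. For each $t$ it induces an
embedding of $\Sigma$ in $\T^d$ whose image $\Gamma(t)$ divides $\T^d$ into
two components. The velocity $u$ is continuous, and $u,p$ are smooth in
$(x,t)$ up to $\Gamma$ from either side.
\end{assumption}

\begin{assumption}[Assumptions on the energy]\label{as:W}
$W(\xi)\ge0$ depends only on $|\xi|$, and $W'$ is Lipschitz. There is a
compact interval $I$, containing all values of $|\nabla X|$ in its interior,
such that $W$ is smooth near $\{|\xi|\in I\}$ and, for some $c_W>0$,
\[
W(\xi|\xi_0):=W(\xi)-W(\xi_0)-W'(\xi_0):(\xi-\xi_0)\ge c_W|\xi-\xi_0|^2
\quad\text{for all $\xi$ and all $|\xi_0|\in I$.}
\]
\end{assumption}

Examples are the Hookean law $\frac12|\xi|^2$, and the law
$\frac12(|\xi|-l_0)_+^2$ with rest length $l_0$ when $|\nabla X|>l_0$.

\begin{assumption}[Assumptions on the kernel]\label{as:ker}
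$\phi$ is smooth, radial, nonnegative, supported in the unit ball, and has
integral one.
\end{assumption}

Let $R=\phi*\phi$, and let $\bar R$ be the compactly supported solution of
$\nabla\bar R=-yR$. Put $c_R=\int_{y_1=0}\bar R>0$ and
$\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$, and define $R_\delta$,
$\bar R_\delta$ likewise. Kernels are extended periodically, and distances
between points of the fluid are taken in $\T^d$. We write $(\cdot,\cdot)$,
$\|\cdot\|_{L^2}$, $\|\cdot\|_{H^1}$ on $\T^d$, and
$\langle\cdot,\cdot\rangle$, $\|\cdot\|_0$, $\|\cdot\|_1$ for the
corresponding objects on $\Sigma$. Constants $C$ may depend on the exact
solution, $T$, $\mu$, $W$ and the kernel, but not on $\delta$ or the
resolution.

Let $n$ be a unit normal of $\Gamma$. Fix $r_0\le\frac12$ such that
$x=X(\theta,t)+r\,n(\theta,t)$ defines smooth coordinates $(\theta,r)$ on
the tube $|r|\le r_0$, with volume element $\J\dd\theta\dd r$. Fix
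$\chi\in C_c^\infty(-r_0,r_0)$ equal to one near zero. With
\[
\B(w,q;\zeta)=(\partial_tw+w\cdot\nabla w,\zeta)
+\mu(\nabla w,\nabla\zeta)-(q,\dv\zeta),
\]
the momentum equation in \eqref{eq:exact} reads
\begin{equation}\label{eq:weak}
\B(u,p;\zeta)=\langle F,\zeta(X)\rangle\qquad\text{for all }\zeta\in H^1.
\end{equation}
It contains the relation $-\mu\jump{\partial_nu}+\jump pn=F/\J$, where a
jump is the value at $r=0+$ minus that at $r=0-$. Since $u$ is continuous
and divergence free, $\jump{\partial_nu}$ is tangential. Hence
\begin{equation}\label{eq:jump}
\mu\jump{\partial_nu}=-P_\tau F/\J.
\end{equation}

\begin{proposition}\label{prop:basic}
\textup{(a)} There is a smooth divergence free field $U$ on
$\T^d\times[0,T]$ with $U=u$ on $\Gamma(t)$.

\textup{(b)} Let $H_s=\exp(s^2\Delta_\Sigma)$, $0<s\le1$, and let
$\mathcal D^i$ be any derivative of order $i$ in $(\theta,s)$. For
$a\in\{0,1\}$ and $i\ge a$,
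\[
\|\mathcal D^iH_se\|_0+s^{\frac{d-1}2}\|\mathcal D^iH_se\|_{L^\infty}
\le C_i\,s^{a-i}\|e\|_a,\qquad \|e-H_se\|_0\le s\|e\|_1.
\]
If $d=2$, then also $\|e-H_se\|_{L^\infty}\le Cs^{1/2}\|e\|_1$.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:basic}.
\end{proof}

\section{Main Results}\label{sec:main}

Let $V_N$ be the space of divergence free trigonometric polynomials of
degree at most $N$, and $\PN$ the $L^2$ projection onto it. Let $\Pi$ be the
componentwise projection onto the eigenfunctions of $-\Delta_\Sigma$ with
eigenvalue at most $L^2$. It is a contraction for $\|\cdot\|_0$ and
$\|\cdot\|_1$. The Galerkin form of \eqref{eq:model} asks for $v\in V_N$ and
$Y=\Pi Y$ such that
\begin{equation}\label{eq:scheme}
\left\{\begin{aligned}
&\B(v,0;\zeta)=\langle G,J_Y\zeta\rangle\quad\text{for all }\zeta\in V_N,\\
&\partial_tY=\Pi\big(J_Yv+M[Y]G\big),\qquad G=\Pi\dv_\Sigma W'(\nabla Y),
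\end{aligned}\right.
\end{equation}
with $v(0)=\PN(\phi_\delta*u(0))$ and $Y(0)=\Pi X(0)$.

\begin{theorem}[Well-Posedness]\label{thm:well}
For every $\delta$, $N$ and $L$, the system \eqref{eq:scheme} has a unique
solution for all $t\ge0$. It satisfies
\[
\frac{\mathrm d}{\mathrm dt}\Big(\frac12\|v\|_{L^2}^2
+\int_\Sigma W(\nabla Y)\dd\theta\Big)
=-\mu\|\nabla v\|_{L^2}^2-\langle M[Y]G,G\rangle\le0.
\]
\end{theorem}

\begin{theorem}[Convergence]\label{thm:conv}
Let $d\in\{2,3\}$ and $\gamma>0$. There are $C,\delta_0>0$ such that for
$\delta\le\delta_0$, $N\ge\delta^{-1-\gamma}$ and $L\ge\delta^{-\gamma}$,
\[
\sup_{0\le t\le T}\Big(\|Y-X\|_{H^1(\Sigma)}
+\|v-\phi_\delta*u\|_{L^2(\T^d)}\Big)\le C\delta^2.
\]
\end{theorem}

\begin{remark}
The difference $\phi_\delta*u-u$ is $O(\delta)$ within distance $\delta$ of
$\Gamma$ and $O(\delta^2)$ elsewhere. So $v-u$ is $O(\delta^2)$ in
$L^1(\T^d)$, and in $L^2$ outside that layer. In terms of the mesh size
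$1/N$, the theorem gives every order below two. No upper bound on $L$ is
needed, and nothing is assumed about the computed membrane.
\end{remark}

The symmetry of the coupling and the sign of $M$ give a relative energy
estimate. We apply it to a comparison velocity adapted to the computed
membrane. The term $M$ then cancels the only truncation error of first
order. Theorem~\ref{thm:peskin}, on Peskin's scheme, uses the same estimate
with another comparison velocity.

\section{Well-Posedness (Theorem~\ref{thm:well})}\label{sec:well}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:well}]
The system \eqref{eq:scheme} is an ordinary differential equation with
locally Lipschitz right-hand side. Since $G=\Pi G$ and $Y=\Pi Y$,
\[
\frac{\mathrm d}{\mathrm dt}\int_\Sigma W(\nabla Y)\dd\theta
=-\langle G,\partial_tY\rangle
=-\langle G,J_Yv\rangle-\langle M[Y]G,G\rangle.
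\]
Adding the first equation with $\zeta=v$ gives the energy identity, and
$M[Y]\ge0$ because $R\ge0$. Thus $v$ stays bounded. As $K$ is bounded and
$W'$ is Lipschitz, $\partial_tY$ grows at most linearly in $Y$. The solution
is therefore global.
\end{proof}

\subsection{Relative energy estimation}

Let $Y=X+e$ and a velocity error $z$ be $C^1$ in time. Define
\begin{gather*}
\sigma=W'(\nabla Y)-W'(\nabla X),\qquad f=\Pi\dv_\Sigma\sigma=G-\Pi F,\\
\E=\frac12\|z\|_{L^2}^2+\frac12\|e\|_0^2
+\int_\Sigma W(\nabla Y|\nabla X)\dd\theta.
\end{gather*}
By Assumption~\ref{as:W}, $\E$ is comparable to $\|z\|_{L^2}^2+\|e\|_1^2$.

\begin{proposition}[Stability]\label{prop:stab}
Suppose that at some time, for a symmetric matrix field $0\le M\le C$, a
function $g$ and a number $\eta\ge0$,
\begin{gather}
\partial_te=\Pi(J_Yz+Mf)+g,\qquad \|J_Yz\|_0\le C\|z\|_{H^1},
\label{eq:S1}\\
\begin{aligned}
\frac12\frac{\mathrm d}{\mathrm dt}\|z\|_{L^2}^2+\mu\|\nabla z\|_{L^2}^2
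\le{}&\langle f,J_Yz\rangle+C\|\partial_te\|_0\|z\|_{L^2}\\
&+C\big(\eta+\|e\|_1+\|z\|_{L^2}\big)\|z\|_{H^1}.
\end{aligned}\label{eq:S2}
\end{gather}
Then at that time
\begin{equation}\label{eq:stab}
\E'+\frac\mu2\|\nabla z\|_{L^2}^2\le C\big(\E+\eta^2+\E^{1/2}\|g\|_1\big).
\end{equation}
\end{proposition}

\begin{proof}
Differentiation gives
\[
\partial_tW(\nabla Y|\nabla X)=\sigma:\nabla\partial_te
+\big(\sigma-W''(\nabla X)\nabla e\big):\nabla\partial_tX.
\]
The last term is at most $C|\nabla e|^2$. This follows from Taylor's formula
where $|\nabla e|$ is small, and from the Lipschitz bound on $W'$ elsewhere.
By \eqref{eq:S1},
\[
\langle\sigma,\nabla\partial_te\rangle
=-\langle f,J_Yz\rangle-\langle Mf,f\rangle+\langle\sigma,\nabla g\rangle.
\]
When we add \eqref{eq:S2}, the terms $\langle f,J_Yz\rangle$ cancel. Using
$|\sigma|\le C|\nabla e|$, we obtain
\[
\E'+\mu\|\nabla z\|_{L^2}^2+\langle Mf,f\rangle
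\le C\E+C(\eta+\E^{1/2})\|z\|_{H^1}
+C\E^{1/2}\big(\|g\|_1+\|\partial_te\|_0\big).
\]
Finally, \eqref{eq:S1} gives
$\|\partial_te\|_0\le C\|z\|_{H^1}+C\langle Mf,f\rangle^{1/2}+\|g\|_0$, and
Young's inequality yields \eqref{eq:stab}.
\end{proof}

\section{Convergence (Theorem~\ref{thm:conv})}\label{sec:conv}

We begin with the truncation errors on the exact membrane.

\begin{theorem}[Consistency]\label{thm:cons}
Let $w_0=\phi_\delta*u$, $p_0=\phi_\delta*p$ and
$M_0=c_RP_\tau/(\mu\J)$. For small $\delta$,
\begin{gather}
|\B(w_0,p_0;\zeta)-\langle F,J_X\zeta\rangle|\le C\delta^2\|\zeta\|_{H^1},
\label{eq:cons1}\\
\|J_Xw_0-\partial_tX+\delta M_0F\|_{W^{1,\infty}(\Sigma)}
+\|M[X]-\delta M_0\|_{W^{1,\infty}(\Sigma)}\le C\delta^2.\label{eq:cons2}
\end{gather}
\end{theorem}
\begin{proof}
See Appendix~\ref{app:cons}.
\end{proof}

Next we move the kink. The construction is used again in
Section~\ref{sec:peskin}, so we state it for a general $C^1$ length
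$\ell(t)$ and a general pair $(w_0,p_0)$. We require that $w_0$ be $C^1$ and
divergence free, and that
\begin{equation}\label{eq:data}
\begin{gathered}
0<\ell\le r_0/4,\qquad|\ell'|\le1,\qquad
|w_0|+|\nabla w_0|+|\partial_tw_0|+|p_0|\le C,\\
|w_0-U|\le C\rho\quad\text{in the tube, where }\rho=(r^2+\ell^2)^{1/2}.
\end{gathered}
\end{equation}
Given $e\in C^1([0,T];H^1(\Sigma))$, set $E=\chi(r)(H_\rho e)(\theta)$ in
the tube and $E=0$ outside. Define
\begin{equation}\label{eq:w}
\begin{gathered}
\Phi(x)=x+E(x),\qquad A=\frac{\nabla\Phi}{\det\nabla\Phi},\qquad k=w_0-U,\\
w=U+(Ak)\circ\Phi^{-1},\qquad q=p_0\circ\Phi^{-1}.
\end{gathered}
\end{equation}
We write $\hat z=z\circ\Phi$ and $\omega=|E|+|\nabla E|+\rho|\nabla^2E|$.

\begin{proposition}\label{prop:move}
There is $c_0\in(0,1]$ such that the following holds whenever
\begin{equation}\label{eq:small}
\|e\|_1\le c_0\,\ell^{(d-1)/2}.
\end{equation}
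The map $\Phi$ is a diffeomorphism of $\T^d$ with
$|\nabla\Phi-I|\le\frac14$. The field $w$ is divergence free, and
\begin{gather}
|w\circ\Phi-w_0|+|(\nabla w)\circ\Phi-\nabla w_0|\le C\omega,\qquad
\sup_r\|\omega(\cdot,r)\|_0\le C\|e\|_1,\label{eq:move1}\\
\|w\|_{W^{1,\infty}}\le C,\qquad\|w-w_0\|_{L^2}\le C\|e\|_1,\qquad
\|\partial_tw\|_{L^2}\le C(1+\|\partial_te\|_0).\label{eq:move2}
\end{gather}
Moreover, for every $z\in H^1$,
\begin{equation}\label{eq:move3}
|\B(w,q;z)-\B(w_0,p_0;\hat z)|
\le C\|e\|_1\|z\|_{H^1}+C\|\partial_te\|_0\|z\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\ell\le\rho\le1$, $|\nabla^i\rho|\le C_i\rho^{1-i}$ and
$|\partial_t\rho|+\rho|\nabla\partial_t\rho|\le C$. Put
$\omega_1=|\partial_tE|+\rho|\nabla\partial_tE|$. For each fixed $r$, the
chain rule and Proposition~\ref{prop:basic}(b) give
\[
\|\omega(\cdot,r)\|_0+\ell^{\frac{d-1}2}\|\omega(\cdot,r)\|_{L^\infty}
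\le C\|e\|_1,\qquad
\|\omega_1(\cdot,r)\|_0\le C(\|e\|_1+\|\partial_te\|_0).
\]
Choose $c_0$ so that \eqref{eq:small} implies $\omega\le\frac14$. Then
$\Phi$ is a diffeomorphism, and $\dv w=0$ by the Piola identity. In the same
way we obtain, for later use,
\begin{equation}\label{eq:highE}
\|\nabla^iE\|_{L^\infty}\le C_i\,\ell^{1-i},\qquad i\ge1.
\end{equation}

Differentiating \eqref{eq:w}, we find
\begin{align*}
(\nabla w)\circ\Phi&=(\nabla U)\circ\Phi+\nabla(Ak)(\nabla\Phi)^{-1},\\
(\partial_tw)\circ\Phi&=(\partial_tU)\circ\Phi+\partial_t(Ak)
-\nabla(Ak)(\nabla\Phi)^{-1}\partial_tE.
\end{align*}
Here $|A-I|\le C\omega$. Derivatives of $A$ occur only multiplied by $k$,
and $|k|\le C\rho$ on their support. Thus $|\nabla A||k|\le C\omega$ and
$|\partial_tA||k|\le C\omega_1$. Since $U$ is smooth, this proves
\eqref{eq:move1} and
\[
|(\partial_tw)\circ\Phi-\partial_tw_0|\le C(\omega+\omega_1).
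\]
Together with $|w_0\circ\Phi-w_0|\le C|E|$, these bounds give
\eqref{eq:move2}.

Now change variables by $\Phi$ in $\B(w,q;z)$. We have
$(\nabla z)\circ\Phi=\nabla\hat z\,(\nabla\Phi)^{-1}$, and both
$(\nabla\Phi)^{-1}-I$ and $\det\nabla\Phi-1$ are $O(\omega)$. So the left
side of \eqref{eq:move3} is at most
$C\int\omega(|\hat z|+|\nabla\hat z|)+C\int\omega_1|\hat z|$, and the
Cauchy--Schwarz inequality concludes the proof.
\end{proof}

The nonlocal operators almost commute with $\Phi$. No negative power of
$\delta$ appears in the following estimates.

\begin{lemma}\label{lem:kernel}
Let $\ell=\delta$ and $Y=X+e$, and assume \eqref{eq:small}. Then
$|M[Y]|\le C\delta$ and, for all $z\in H^1$,
\begin{gather}
\|J_Yz\|_0\le C\|z\|_{H^1},\qquad
\|J_Yz-J_X\hat z\|_{L^1(\Sigma)}\le C\|e\|_1\|z\|_{H^1},\label{eq:ker1}\\
\|J_Yw-J_Xw_0\|_1+\|M[Y]-M[X]\|_1\le C\|e\|_1.\label{eq:ker2}
\end{gather}
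\end{lemma}
\begin{proof}
See Appendix~\ref{app:kernel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Take $\ell=\delta$, $w_0=\phi_\delta*u$, $p_0=\phi_\delta*p$ and $e=Y-X$.
Condition \eqref{eq:data} holds because $u$ is Lipschitz in $(x,t)$ and
$u=U$ on $\Gamma$. Since $L\ge\delta^{-\gamma}$, each of the smooth
functions $X$, $\partial_tX$, $F$ and $M_0F$ differs from its image under
$\Pi$ by $O(\delta^2)$ in $C^1(\Sigma)$. In particular
$\|e(0)\|_1\le C\delta^2$. Let $[0,T_*]\subset[0,T]$ be the maximal interval
on which \eqref{eq:small} holds, and define $w,q$ there by \eqref{eq:w}.

By \eqref{eq:highE} and $|\nabla^iw_0|\le C_i\delta^{-i}$, we have
$\|w\|_{H^i}\le C_i\delta^{-i}$ for every $i$. Choosing $i$ large in terms
of $\gamma$ gives
\begin{equation}\label{eq:trunc}
\|w-\PN w\|_{W^{1,\infty}}\le CN^{3-i}\delta^{-i}\le C\delta^2.
\end{equation}
Let $z=v-\PN w\in V_N$. We verify the hypotheses of
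Proposition~\ref{prop:stab}.

Since $(v\cdot\nabla z,z)=0$, testing \eqref{eq:scheme} with $z$ gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|z\|_{L^2}^2+\mu\|\nabla z\|_{L^2}^2
=\langle f,J_Yz\rangle-(z\cdot\nabla\PN w,z)
+\big[\langle\Pi F,J_Yz\rangle-\B(\PN w,0;z)\big].
\]
The middle term is at most $C\|z\|_{L^2}^2$. To estimate the bracket we pass
along the chain
\[
\B(\PN w,0;z),\quad\B(w,q;z),\quad\B(w_0,p_0;\hat z),\quad
\langle F,J_X\hat z\rangle,\quad\langle\Pi F,J_Yz\rangle.
\]
The first step costs $C\delta^2\|z\|_{H^1}$ by \eqref{eq:trunc}, because
$\dv z=0$ and $(\partial_t\PN w,z)=(\partial_tw,z)$. The other three steps
are estimated by \eqref{eq:move3}, \eqref{eq:cons1} and \eqref{eq:ker1}.
Thus \eqref{eq:S2} holds with $\eta=\delta^2$.

The second equation of \eqref{eq:scheme} gives \eqref{eq:S1} with $M=M[Y]$
and
\[
g=\Pi\big(J_Y\PN w+M[Y]\Pi F\big)-\partial_tX.
\]
By \eqref{eq:trunc}, \eqref{eq:ker2} and then \eqref{eq:cons2},
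\begin{equation}\label{eq:g}
\|g\|_1\le\|J_Xw_0+M[X]F-\partial_tX\|_1+C(\delta^2+\|e\|_1)
\le C(\delta^2+\|e\|_1).
\end{equation}

Proposition~\ref{prop:stab} now gives $\E'\le C(\E+\delta^4)$. As
$z(0)=\PN(w_0-w)(0)$, \eqref{eq:move2} shows that $\E(0)\le C\delta^4$.
Hence $\E\le C\delta^4$ on $[0,T_*]$. For small $\delta$ this makes
\eqref{eq:small} strict, so $T_*=T$. Finally
$v-w_0=z+(\PN w-w)+(w-w_0)$ is $O(\delta^2)$ in $L^2$.
\end{proof}

\section{The classical model}\label{sec:classical}

For the kernels of Assumption~\ref{as:ker}, second order is lost without
$M$ as soon as the force has a tangential component.

\begin{theorem}\label{thm:first}
Let $(v,Y)$ solve \eqref{eq:scheme} with $M$ deleted, with $N,L$ as in
Theorem~\ref{thm:conv}. Put
$\mathrm{err}=\sup_{t\le T}(\|Y-X\|_1+\|v-\phi_\delta*u\|_{L^2})$. If
$P_\tau F\not\equiv0$, then $\mathrm{err}\ge c\delta$ for some $c>0$ and all
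small $\delta$. If $d=2$, then $\mathrm{err}\le C\delta$ for small $\delta$.
\end{theorem}

\begin{proof}
In the preceding proof only \eqref{eq:g} changes. By \eqref{eq:cons2} it
becomes
\[
\|g+\delta M_0F\|_1\le C(\delta^2+\|e\|_1).
\]
As long as \eqref{eq:small} holds, Proposition~\ref{prop:stab} gives
\begin{equation}\label{eq:first}
\E'+\frac\mu2\|\nabla z\|_{L^2}^2\le C(\E+\delta^4+\delta\E^{1/2}).
\end{equation}
Thus $\|e\|_1+\|z\|_{L^2}\le C\delta$. For $d=2$ this makes \eqref{eq:small}
strict, and the upper bound follows.

For the lower bound, suppose that $\mathrm{err}\le\epsilon\delta$ with
$\epsilon\le c_0$. Then \eqref{eq:small} holds on $[0,T]$, and
$\E^{1/2}\le C(\epsilon+\delta)\delta$. Integrating \eqref{eq:first} gives
$\int_0^T\|z\|_{H^1}^2\dd t\le C(\epsilon+\delta)\delta^2$. We integrate
$\partial_te=\Pi J_Yz+g$ in time and divide by $\delta$ to get
\[
\sup_{t\le T}\Big\|\int_0^tM_0F\dd s\Big\|_0\le C(\epsilon+\delta)^{1/2}.
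\]
The left side is a fixed positive number, so $\epsilon$ and $\delta$ cannot
both be small.
\end{proof}

\section{Peskin's finite difference scheme}\label{sec:peskin}

We now take $d=2$ and $\Sigma=\R/\mathbb Z$, and consider the spatial
discretization of \cite{Peskin02}. Its kernel is a fixed number of cells
wide and is not resolved by the grid.

The fluid grid has spacing $h$ and inner product
$(a,b)_h=h^2\sum_xa(x)\cdot b(x)$. Let $D^0$ be the centered gradient and
$\Delta_h$ the five-point Laplacian, and set
$S_h(a)b=\frac12\sum_i\big(a_iD_i^0b+D_i^0(a_ib)\big)$. The markers are
$\theta_j=j\Delta\theta$, with difference quotients $D_\pm$. In place of
Assumption~\ref{as:ker}, let $\varphi:\R^2\to\R$ be Lipschitz with compact
support, and suppose that
\begin{equation}\label{eq:moments}
\sum_{m\in\mathbb Z^2}\varphi(m-y)=1,\qquad
\sum_{m\in\mathbb Z^2}(m-y)\varphi(m-y)=0\qquad\text{for all }y.
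\end{equation}
This includes the three-point and four-point IB kernels. With
$\varphi_h=h^{-2}\varphi(\cdot/h)$, the scheme is
\begin{equation}\label{eq:peskin}
\left\{\begin{aligned}
&\partial_tv+S_h(v)v+D^0\pi-\mu\Delta_hv
=\sum_jG_j\,\varphi_h(x-Y_j)\Delta\theta,\qquad D^0\cdot v=0,\\
&\partial_tY_j=(J_Yv)_j:=h^2\sum_xv(x)\varphi_h(x-Y_j),\qquad
G=D_-W'(D_+Y).
\end{aligned}\right.
\end{equation}
Initially $Y_j=X_j:=X(\theta_j)$, and $v$ is the orthogonal projection of
the grid values of $u$ onto $\{D^0\cdot v=0\}$. We identify marker functions
with their piecewise linear interpolants. We do the same for grid functions,
cutting each cell into two triangles. The discrete and continuous $L^2$
norms are then uniformly equivalent, and
$-(\Delta_ha,b)_h=(\nabla a,\nabla b)$.

\begin{theorem}[Convergence (Peskin's scheme)]\label{thm:peskin}
The scheme \eqref{eq:peskin} has a unique global solution $(v,Y)$. For every
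$\kappa>0$ there are $C,h_0>0$ such that, for $h\le h_0$ and
$\Delta\theta\le\kappa h$, the error $e_j=Y_j-X_j$ satisfies
\[
\sup_{0\le t\le T}\big(\|e\|_{H^1(\Sigma)}+\|v-u\|_h\big)\le Ch^{1/2}.
\]
\end{theorem}

Interpolating a kink from the grid produces an error whose derivative along
the membrane is of order one. To avoid this, we remove the kink from a strip
of width $\ell$ and let the strip follow the computed membrane.

The field $u-U$ is divergence free and vanishes on $\Gamma$. In the tube it
therefore equals $\nabla^\perp\psi$, where $\psi/r^2$ is smooth in $(x,t)$
up to $\Gamma$ from either side. Let $\vartheta$ be smooth, zero on $[-1,1]$
and one outside $[-2,2]$. Set
\[
w_0=U+\nabla^\perp\big(\vartheta(r/\ell)\psi\big)\ \text{ in the tube},
\qquad w_0=u\ \text{ outside},\qquad p_0=p.
\]
For $\ell\le r_0/4$ and $|\ell'|\le1$, the bounds \eqref{eq:data} hold
uniformly in $\ell$. Also $w_0=U$ for $|r|\le\ell$, $w_0=u$ for
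$|r|\ge2\ell$, and $|w_0-u|\le C\ell$. The strip has area $O(\ell)$, so
\eqref{eq:weak} gives
\begin{equation}\label{eq:strip}
\|\nabla(w_0-u)\|_{L^2}\le C\ell^{1/2},\qquad
|\B(w_0,p;\zeta)-\langle F,\zeta(X)\rangle|\le C\ell^{1/2}\|\zeta\|_{H^1}.
\end{equation}

Define $w,q$ by \eqref{eq:w}. Let $\bar w(x)$ be the mean of $w$ over
$x+[-\frac h2,\frac h2]^2$, and define the grid function
$w_h=\mathcal A_hw$ by
\[
w_h^1(x)=\frac1{2h}\int_{-h}^h\bar w^1(x_1,x_2+s)\dd s,\qquad
w_h^2(x)=\frac1{2h}\int_{-h}^h\bar w^2(x_1+s,x_2)\dd s.
\]
Then $4h^2D^0\cdot w_h(x)$ is the flux of $\bar w$ out of $x+[-h,h]^2$, so
$D^0\cdot w_h=0$. The next lemma replaces Lemma~\ref{lem:kernel}. In it
$F^h=D_-W'(D_+X)$, and pairings of marker functions are sums with weight
$\Delta\theta$.

\begin{lemma}\label{lem:grid}
After decreasing $c_0$, there is $\Lambda_0\ge1$ with the following
property. Assume \eqref{eq:data}, \eqref{eq:small},
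$\log(\ell/h)\ge\Lambda_0$, and $\eta^2:=\ell\log(\ell/h)\le1$. Then, for
every grid function $z$ with $D^0\cdot z=0$,
\begin{gather}
\|J_Yw_h-\partial_tX\|_1\le C(h+\|e\|_1),\qquad
\|J_Yz\|_0\le C\|z\|_{H^1},\label{eq:grid1}\\
\big|(\partial_tw_h+S_h(w_h)w_h-\mu\Delta_hw_h,z)_h
-\langle F^h,J_Yz\rangle\big|
\le C\eta\|z\|_{H^1}+C\|\partial_te\|_0\|z\|_{L^2}.\label{eq:grid2}
\end{gather}
Here $\partial_tX$ is evaluated at the markers, and $C$ does not depend on
$\ell/h$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:grid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peskin}]
The operator $S_h(a)$ is skew-symmetric, and spreading is adjoint to $J_Y$.
Existence and uniqueness follow as in Theorem~\ref{thm:well}.

Let $\Lambda\ge1$ be a constant to be chosen, and put
\[
\ell(t)=h\exp\big(\Lambda_0\exp(\Lambda t)\big),\qquad\text{so that}\qquad
\ell'=\Lambda\eta^2.
\]
For $h\le h_0(\Lambda)$ we have $\ell\le r_0/4$ and $\eta^2\le\ell'\le1$ on
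$[0,T]$. Let $[0,T_*]\subset[0,T]$ be the maximal interval on which
\eqref{eq:small} holds, and set $z=v-w_h$ there. Then $D^0\cdot z=0$, and
\[
(S_h(v)v,z)_h=(S_h(w_h)w_h,z)_h+(S_h(z)w_h,z)_h.
\]
The last term is bounded by $C\|z\|_{L^2}\|z\|_{H^1}$, by summation by parts
and the bound on $\|w\|_{W^{1,\infty}}$.

We test \eqref{eq:peskin} with $z$ and use Lemma~\ref{lem:grid}. This gives
\eqref{eq:S1} and \eqref{eq:S2}, in the discrete norms, with $\Pi=I$, $M=0$,
$f=G-F^h$ and $g=J_Yw_h-\partial_tX$. The proof of
Proposition~\ref{prop:stab} applies word for word with sums in place of
integrals and $D_+,D_-$ in place of $\nabla,\dv_\Sigma$, since
$|D_+X|\in I$ for small $h$. Hence $\E'\le C_*(\E+\eta^2)$, where $C_*$ is
independent of $\Lambda$.

At $t=0$ we have $e=0$ and $w=w_0=u+O(h)$, so $\E(0)\le Ch^2$. Since
$\int_0^t\eta^2\dd s\le\ell(t)/\Lambda$, Gronwall's inequality gives
\[
\|e\|_1^2+\|z\|_h^2\le C_{**}\Big(h^2+\frac{\ell(t)}\Lambda\Big)
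\qquad\text{on }[0,T_*],
\]
with $C_{**}$ independent of $\Lambda$. Choose $\Lambda\ge4C_{**}/c_0^2$,
and then $h_0$ small. The right side is then at most $c_0^2\ell/2$, so
$T_*=T$. With $\Lambda$ now fixed, $\ell\le Ch$. Finally, by
\eqref{eq:move2},
\[
\|v-u\|_h\le\|z\|_h+\|w-u\|_{L^2}+\|\mathcal A_hu-u\|_h\le Ch^{1/2}.
\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:end}

The boundary equation of Wang and Shi, written on a moving membrane, gives
an immersed boundary model that dissipates energy and converges with second
order in two and three dimensions. The stability argument behind this result
also proves convergence of Peskin's finite difference scheme in two
dimensions.

Our results assume a piecewise smooth exact solution and keep time
continuous. The second order estimate requires a kernel that is resolved by
the fluid discretization. For Peskin's scheme the proved order is one half,
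while computations show order one. The sharp rate for that scheme, and its
convergence in three dimensions, are not settled here.

\appendix
\begin{center}{\Large\bf Appendices}\end{center}

\section{Proof in Section~\ref{sec:prelim}}

\subsection{Proof of Proposition~\ref{prop:basic}}\label{app:basic}

(a) In the tube, a field with components $(U^\theta,U^r)$ has divergence
$\J^{-1}\big(\dv_\Sigma(\J U^\theta)+\partial_r(\J U^r)\big)$. Let
$\alpha=\J u^r$ and $\beta=\J u^\theta$ at $r=0$. Since $\Gamma$ bounds a
region, $\int_\Sigma\alpha\dd\theta=\int_\Gamma u\cdot n\dd S=0$. Define
\[
\J U^r=\chi\alpha-r\chi\dv_\Sigma\beta,\qquad
\J U^\theta=(r\chi)'\beta-\chi'\,\nabla\Delta_\Sigma^{-1}\alpha,
\]
and extend by zero. This field is smooth and divergence free, and it equals
$u$ at $r=0$.

(b) For $\lambda\ge0$ we have
$|\partial_s^m\exp(-s^2\lambda^2)|\le C_m\lambda^m\exp(-s^2\lambda^2/2)$.
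Expansion in eigenfunctions gives
$\|\partial_s^mH_se\|_{H^l(\Sigma)}\le Cs^{a-l-m}\|e\|_a$ for $l+m\ge a$.
The $L^\infty$ bounds follow from the interpolation inequality
$\|f\|_{L^\infty}\le C\|f\|_0^{1-\nu}\|f\|_{H^2(\Sigma)}^\nu$ with
$\nu=(d-1)/4$. The bound on $\|e-H_se\|_0$ follows from
$1-\exp(-s^2\lambda^2)\le s\lambda$. For $d=2$, we integrate
$\|\partial_sH_se\|_{L^\infty}\le Cs^{-1/2}\|e\|_1$ in $s$. \qed

\section{Proof in Section~\ref{sec:conv}}

\subsection{Proof of Theorem~\ref{thm:cons}}\label{app:cons}

Testing \eqref{eq:weak} with $\phi_\delta*\zeta$ gives
\[
\B(w_0,p_0;\zeta)-\langle F,J_X\zeta\rangle
=\big(\phi_\delta*(u\otimes u)-w_0\otimes w_0,\nabla\zeta\big).
\]
The tensor on the right is the covariance of $u$ under the probability
density $\phi_\delta(x-\cdot)$. It is $O(\delta^2)$ because $u$ is
Lipschitz. This proves \eqref{eq:cons1}.

From $\nabla\bar R=-yR$, integration by parts on a half-space and on the
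hyperplane $n^\perp$ gives
\begin{equation}\label{eq:cR}
\int_{\R^d}R(y)|n\cdot y|\dd y=2c_R,\qquad
\int_{n^\perp}R(y)\,y\otimes y\dd S_y=c_RP_\tau.
\end{equation}

We have $J_Xw_0=(R_\delta*u)(X)$. Extending $u$ smoothly from each side, we
write $u=u_0+|r|u_1$ near $\Gamma$, with $u_0,u_1$ smooth. On $\Gamma$,
$u_0=u$ and $u_1=\frac12\jump{\partial_nu}$. Since $R$ is even,
$R_\delta*u_0=u_0+O(\delta^2)$ in $C^1$. For the other part,
\[
\big(R_\delta*(|r|u_1)\big)(X)
=\delta\int R(y)\,|s|\,u_1(X+\delta y)\dd y,\qquad
s=\frac{r(X+\delta y)}\delta.
\]
Here $s-n\cdot y$ and its $\theta$ derivative are $O(\delta)$. The signs of
$s$ and $n\cdot y$ differ only where $|n\cdot y|\le C\delta$, and this part
of the support of $R$ has measure $O(\delta)$. Differentiating under the
integral and using \eqref{eq:cR}, we see that the last integral is
$2c_Ru_1(X)+O(\delta)$ in $W^{1,\infty}(\Sigma)$. By \eqref{eq:jump},
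$2c_Ru_1(X)=-M_0F$. As $u(X)=\partial_tX$, this proves the first bound in
\eqref{eq:cons2}.

In the integral defining $M[X](\theta)$, only points $\theta'$ within
distance $C\delta$ of $\theta$ contribute. In a chart with volume density
$\nu(\theta)$, put $\theta'=\theta+\delta\xi$. Then
\[
M[X](\theta)=\frac\delta\mu\int R(y_\delta)\,y_\delta\otimes y_\delta\,
\nu(\theta+\delta\xi)\dd\xi,\qquad
y_\delta=\frac{X(\theta+\delta\xi)-X(\theta)}\delta.
\]
The integral is smooth in $(\theta,t,\delta)$ up to $\delta=0$. There it
equals $c_RP_\tau/\J$, by \eqref{eq:cR}. This proves the second bound. \qed

\subsection{Proof of Lemma~\ref{lem:kernel}}\label{app:kernel}

Let $b=Y-\Phi(X)=e-H_\delta e$ and $Z=\{\theta:|b(\theta)|>\delta\}$. By
Proposition~\ref{prop:basic}(b) and \eqref{eq:small},
\begin{equation}\label{eq:Z}
\|b\|_0\le\delta\|e\|_1,\qquad|Z|\le\|e\|_1^2\le\delta^{d-1}.
\end{equation}
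If $\theta\notin Z$ and $|Y(\theta)-y|\le2\delta$, then
$|X(\theta)-\Phi^{-1}(y)|\le4\delta$. Therefore
\begin{equation}\label{eq:density}
\big|\{\theta:|Y(\theta)-y|\le2\delta\}\big|\le C\delta^{d-1}
\qquad\text{for every }y,
\end{equation}
and the same holds for $X$. In particular $|M[Y]|\le C\delta$.

For $s\le3\delta$ let
$Q_sf(\theta)=\big(s^{-d}\int_{|y|\le s}|f(X(\theta)+y)|^2\dd y\big)^{1/2}$,
and put $Q=Q_{3\delta}$. Fubini's theorem gives
\begin{equation}\label{eq:Q}
\|Q_sf\|_0^2\le\frac Cs\int_{|r|\le s}|f|^2\dd x
\le C\sup_{|r|\le r_0}\|f(\cdot,r)\|_0^2.
\end{equation}
By the trace theorem, $\|Q\hat z\|_0\le C\|z\|_{H^1}$.

\emph{The interpolation operator.} Changing variables by $\Phi$, we have
\[
J_Yf-J_X\hat f=\int\Xi(\theta,x)\hat f(x)\dd x,\qquad
\Xi=\phi_\delta(\Phi(x)-Y)\det\nabla\Phi(x)-\phi_\delta(x-X).
\]
For $\theta\notin Z$ both terms of $\Xi$ are supported in
$|x-X|\le3\delta$. Since $\Phi(x)-Y=(x-X)+E(x)-E(X)-b$,
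\[
|\Xi|\le C\delta^{-d}\Big(\frac{|b|}\delta+|\nabla E(x)|
+\int_0^1|\nabla E(X+s(x-X))|\dd s\Big).
\]
The Cauchy--Schwarz inequality gives, outside $Z$,
\begin{equation}\label{eq:m}
|J_Yf-J_X\hat f|\le Cm\,Q\hat f,\qquad
m=\frac{|b|}\delta+Q\omega+\int_0^1Q_{3s\delta}\,\omega\dd s.
\end{equation}
By \eqref{eq:Z}, \eqref{eq:Q} and \eqref{eq:move1}, $\|m\|_0\le C\|e\|_1$.

We have $|J_X\hat z|\le CQ\hat z$ everywhere and $|J_Yz|\le CQ\hat z$
outside $Z$. On $Z$ we use $|J_Yz|\le C\delta^{-d/6}\|z\|_{L^6}$ and
$|Z|\delta^{-d/3}\le1$. This proves the first bound in \eqref{eq:ker1}. The
second follows from \eqref{eq:m} outside $Z$, and on $Z$ from
\[
\int_Z\big(|J_Yz|+|J_X\hat z|\big)\dd\theta\le C|Z|^{1/2}\|z\|_{H^1}.
\]

For bounded $f$, \eqref{eq:m} and \eqref{eq:Z} give
$\|J_Yf-J_X\hat f\|_0\le C\|e\|_1\|f\|_{L^\infty}$. We apply this to $f=w$
and $f=\nabla w$, and use \eqref{eq:move1} and $J_X\omega\le CQ\omega$. This
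yields
\[
\|J_Yw-J_Xw_0\|_0+\|J_Y\nabla w-J_X\nabla w_0\|_0\le C\|e\|_1.
\]
Since $\nabla(J_Yw)=(J_Y\nabla w)\nabla Y$ and $J_Y\nabla w$ is bounded, the
first half of \eqref{eq:ker2} follows.

\emph{The matrix $M$.} For $i=0,1$ let
$N_i[Y](\theta)=\int_\Sigma\nabla^iK(Y(\theta)-Y(\theta'))\dd\theta'$. Then
$M[Y]=N_0[Y]$ and $\nabla M[Y]=N_1[Y]\nabla Y$. The kernel is supported in
$|y|\le2\delta$, and $|\nabla^iK|\le C\delta^{2-d-i}$ for $i\le2$. By
\eqref{eq:density}, $N_i[Y]$ and $N_i[X]$ are bounded. It remains to show
that $\|N_i[Y]-N_i[X]\|_0\le C\|e\|_1$. We distinguish three contributions.

The points $\theta\in Z$ contribute at most $C|Z|^{1/2}$. The part of the
integrals over $\theta'\in Z$ is bounded by
\[
C\delta^{1-d}\int_\Sigma
\big(\mathbf 1_{|Y(\theta)-Y(\theta')|\le2\delta}
+\mathbf 1_{|X(\theta)-X(\theta')|\le2\delta}\big)
\mathbf 1_Z(\theta')\dd\theta'.
\]
By \eqref{eq:density} and Schur's test, its $L^2$ norm is at most
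$C|Z|^{1/2}$. Finally, if $\theta,\theta'\notin Z$, the difference of the
integrands vanishes unless $\operatorname{dist}(\theta,\theta')\le C\delta$,
and it is at most $C\delta^{-d}|e(\theta)-e(\theta')|$. The squared $L^2$
norm of this part is at most
\[
C\delta^{-d-1}\iint_{\operatorname{dist}(\theta,\theta')\le C\delta}
|e(\theta)-e(\theta')|^2\dd\theta\dd\theta'\le C\|\nabla e\|_0^2.
\]
In view of \eqref{eq:Z}, this completes the proof. \qed

\section{Proof in Section~\ref{sec:peskin}}

\subsection{Proof of Lemma~\ref{lem:grid}}\label{app:grid}

\emph{The marker velocity.} By Proposition~\ref{prop:basic}(b) and
\eqref{eq:small},
\[
|Y_j-\Phi(X_j)|=|(e-H_\ell e)(\theta_j)|\le Cc_0\ell\le\ell/4
\]
if $c_0$ is small. Choose $\Lambda_0$ so large that $(J_Yw_h)_j$ depends
only on the values of $w$ within distance $\ell/4$ of $Y_j$. The map
$\Phi^{-1}$ sends these points into $|r|\le\ell$, where $k=0$. So $w=U$ at
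all of them, and
\[
(J_Yw_h)_j=U_h(Y_j),\qquad
U_h(y):=h^2\sum_x(\mathcal A_hU)(x)\varphi_h(x-y).
\]
The map $U\mapsto U_h$ is local and, by \eqref{eq:moments}, reproduces
affine functions. Since $\varphi$ is Lipschitz, Taylor's formula gives
$\|U_h-U\|_{W^{1,\infty}}\le Ch$. Now $\partial_tX_j=U(X_j)$, and
\[
U_h(Y_j)-U(X_j)=(U_h-U)(Y_j)+\int_0^1\nabla U(X_j+se_j)\,e_j\dd s.
\]
This is at most $C(h+|e_j|)$. As $e$ is bounded, its difference quotient is
at most $C(h+|e_j|+|D_+e_j|)$. This proves the first bound in
\eqref{eq:grid1}.

\emph{The force.} We use the discrete Sobolev inequality
\cite[Section~4.9]{BS08}. After scaling and Poincar\'e's inequality, it
states that for piecewise linear $z$ and a square $\mathcal S$ of side
$s\ge2h$ made of grid cells,
\[
\operatorname{osc}_{\mathcal S}z
\le C\big(\log(s/h)\big)^{1/2}\|\nabla z\|_{L^2(\mathcal S)}.
\]
For $\theta\in[\theta_j,\theta_{j+1})$, the point $\Phi(X(\theta))$ and the
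stencil of $(J_Yz)_j$ lie in such a square $\mathcal S_j$, of side
comparable to $\ell$. The interpolation weights sum to one and their
absolute sum is bounded. Hence
\[
|(J_Yz)_j-\hat z(X(\theta))|^2
\le C\log(\ell/h)\,\|\nabla z\|_{L^2(\mathcal S_j)}^2.
\]
Since $\Phi\circ X$ is bi-Lipschitz, each point belongs to at most
$C\ell/\Delta\theta$ of the squares. Summation gives
\begin{equation}\label{eq:tr}
\sum_j\int_{\theta_j}^{\theta_{j+1}}|(J_Yz)_j-\hat z(X(\theta))|^2\dd\theta
\le C\eta^2\|\nabla z\|_{L^2}^2.
\end{equation}
With the trace theorem for $\hat z$, this proves the second bound in
\eqref{eq:grid1}. Also $|F^h_j-F(\theta)|\le Ch$ on
$[\theta_j,\theta_{j+1})$. Combining \eqref{eq:tr}, \eqref{eq:strip},
\eqref{eq:move3} and $\|e\|_1\le\ell^{1/2}\le\eta$, we obtain
\begin{equation}\label{eq:half}
|\B(w,q;z)-\langle F^h,J_Yz\rangle|
\le C\eta\|z\|_{H^1}+C\|\partial_te\|_0\|z\|_{L^2}.
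\end{equation}

It remains to compare the four terms of $\B(w,q;z)$ with their discrete
counterparts. The functions $q$ and $(\nabla u)\circ\Phi^{-1}$ are bounded,
and they are uniformly Lipschitz on every disc that misses $\Phi(\Gamma)$.
Let $\mathcal O_x$ be the disc of radius $5h$ about a grid point $x$. Only
$O(1/h)$ of these discs meet $\Phi(\Gamma)$. Moreover
$\|\nabla w-(\nabla u)\circ\Phi^{-1}\|_{L^2}\le C\ell^{1/2}$, by
\eqref{eq:move1} and \eqref{eq:strip}. So there are numbers $q_x$ and
matrices $a_x$ such that
\begin{equation}\label{eq:osc}
\sum_x\int_{\mathcal O_x}\big(|q-q_x|^2+|\nabla w-a_x|^2\big)\le C\ell.
\end{equation}

\emph{Viscosity.} Each difference quotient of $w_h$ near $x$ is an average
of the corresponding derivative of $w$ over $\mathcal O_x$, with weight at
most $Ch^{-2}$. Thus \eqref{eq:osc} gives
\begin{equation}\label{eq:gradwh}
\|\nabla w_h-\nabla w\|_{L^2}+\|D^0w_h-\nabla w\|_{L^2}\le C\ell^{1/2},
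\end{equation}
where $D^0w_h$ is taken constant on the square of side $h$ centered at each
grid point. In particular,
\[
|(-\Delta_hw_h,z)_h-(\nabla w,\nabla z)|\le C\ell^{1/2}\|\nabla z\|_{L^2}.
\]

\emph{Convection.} The difference quotients of $w_h$ are bounded and
$D^0\cdot w_h=0$. The discrete product rule then gives
$S_h(w_h)w_h=w_h\cdot D^0w_h+O(h)$. We also have $w_h=w+O(h)$, and $z$
differs from its piecewise constant interpolant by at most
$Ch\|\nabla z\|_{L^2}$ in $L^2$. By \eqref{eq:gradwh},
\[
|(S_h(w_h)w_h,z)_h-(w\cdot\nabla w,z)|\le C\ell^{1/2}\|z\|_{H^1}.
\]

\emph{Pressure.} Let $x^i$ be the next grid point after $x$ in direction
$i$. On the two triangles adjacent to the edge $[x,x^i]$, the derivative
$\partial_iz^i$ equals $D_i^+z^i(x)=(z^i(x^i)-z^i(x))/h$. Let $q_{x,i}$ be
the mean of $q$ over these triangles. Then
\begin{align*}
(q,\dv z)&=h^2\sum_{x,i}q_{x,i}\,D_i^+z^i(x),\\
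0=h^2\sum_xq_x\,D^0\cdot z(x)
&=h^2\sum_{x,i}\frac{q_x+q_{x^i}}2\,D_i^+z^i(x).
\end{align*}
Subtracting and using \eqref{eq:osc} gives
$|(q,\dv z)|\le C\ell^{1/2}\|\nabla z\|_{L^2}$.

\emph{Time derivative.} We have $(\partial_tw_h,z)_h=(\partial_tw,z^*)$,
where $z^*=\mathcal A_h^*z$. Each component of $z^*(y)$ is a convex
combination of grid values of $z$ within distance $3h$ of $y$. Hence
$\|z^*-z\|_{L^2}\le C\min(h\|\nabla z\|_{L^2},\|z\|_{L^2})$. By
\eqref{eq:move2},
\[
|(\partial_tw_h,z)_h-(\partial_tw,z)|
\le Ch\|\nabla z\|_{L^2}+C\|\partial_te\|_0\|z\|_{L^2}.
\]

These four estimates and \eqref{eq:half} prove \eqref{eq:grid2}. \qed

\end{document}
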